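# Vortex lines at Navier–Stokes singularities: the Constantin–Fefferman criterion without a modulus of continuity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a suitable weak solution of the three-dimensional Navier–Stokes equations is regular if, in the region of high vorticity, the angle between any two tangents of the same vortex line stays uniformly below $\pi/2$. No blow-up rate is assumed, and different vortex lines are never compared. In particular, any modulus of continuity of the vorticity direction prevents blow-up. This removes the Hölder exponent $1/2$ of Beirão da Veiga and Berselli, the Type I hypothesis of Giga and Miura for finite-energy solutions, and a restriction left open by Lei, Ren and Tian.

## 1. Introduction

Let $Q_r(x,t)=B_r(x)\times(t-r^2,t)$ and $Q_r=Q_r(0,0)$. We consider suitable weak solutions of
$$\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \operatorname{div}u=0\qquad\text{in }Q_1 .$$
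Thus $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$, $p\in L^{3/2}$, and the local energy inequality holds. We assume $f\in C^\infty(\overline{Q_1})$. After absorbing a gradient into $p$, we may assume $\operatorname{div}f=0$.

A point $X\in B_1\times(-1,0]$ is *regular* if $u$ is bounded in some $Q_r(X)$, and *singular* otherwise. Put $\omega=\operatorname{curl}u$ and $\xi=\omega/|\omega|$.

### Known results

Consider the unforced problem and the condition
$$|\xi(x,t)\times\xi(y,t)|\le \eta(|x-y|)\quad\text{whenever }|\omega(x,t)|,\ |\omega(y,t)|>M. \tag{1}$$

- Constantin and Fefferman [CF] proved regularity for $\eta(r)=Cr$.
- Beirão da Veiga and Berselli [BB] reached $\eta(r)=Cr^{1/2}$. Whether a smaller exponent gives regularity, or even any gain of integrability, is posed as an open problem in [BdV].
- Giga and Miura [GM] allowed any modulus of continuity of $\xi$, but assumed the Type I rate $\|u(t)\|_\infty\le C(T-t)^{-1/2}$.
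- Lei, Ren and Tian [LRT, Theorem 1.1] proved regularity when the high vorticity lies in a double cone with a *fixed* axis.
- They also proved regularity when $|\xi(x,t)\times\xi(y,t)|<1-\delta$ wherever $\omega\neq0$ [LRT, Corollary 1.6]. They point out that this does not contain [CF] or [BB], because they could not restrict the hypothesis to $\{|\omega|>M\}$.

Other variants impose a smallness condition on the angle [Be] or a prescribed critical form of the singularity [Gr].

### New results

A *vortex arc* at time $t$ is a curve $\gamma:[0,L]\to B_1$, passing through regular points where $\omega\ne0$, with $\gamma'=\xi(\gamma,t)$. It need not be injective. We call it

- *$M$-intense* if $|\omega(\cdot,t)|>M$ along it;
- *$\delta$-acute* if $\gamma'(s)\cdot\gamma'(s')\ge\delta$ for all $s,s'$;
- *$\delta$-monotone* if $\gamma'\cdot e\ge\delta$ for some unit vector $e$;
- *$\Lambda$-uncoiled* if $|\{s:\gamma(s)\in B_r(x)\}|\le\Lambda r$ for all $x$ and $r$.

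A $\delta$-acute arc is $\delta$-monotone, and a $\delta$-monotone arc is $(2/\delta)$-uncoiled.

**Theorem 1.** *Let $M,\delta>0$. Assume one of the following.*

*(a) For a.e. $t$, every $M$-intense vortex arc at time $t$ is $\delta$-acute.*

*(b) For a.e. $t$ there is a unit vector $e(t)$ such that $|\xi(x,t)\cdot e(t)|\ge\delta$ at all regular points with $|\omega(x,t)|>M$. No regularity of $e(t)$ is required.*

*Then every point of $B_1\times(-1,0]$ is regular.*

So arbitrarily near any singular point there are vortex arcs of arbitrarily high intensity whose end tangents make an angle of at least $\pi/2-o(1)$. This includes the singularities with smooth forcing constructed by OpenAI (see [LR]). Part (b) contains [LRT, Theorem 1.1]. Either part gives [LRT, Corollary 1.6] with an arbitrary threshold $M$.

**Corollary 2.** *Let $u$ be a strong solution on $\mathbb R^3\times[0,T)$, $T<\infty$, with $f=0$ and $u(0)\in H^1$. Suppose that, for some $M,\rho>0$ and $\delta\in(0,1)$, one of the following holds for all $t\in(0,T)$.*

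*(i) $|\xi(x,t)\times\xi(y,t)|\le1-\delta$ whenever $|x-y|\le\rho$ and $|\omega(x,t)|,|\omega(y,t)|>M$.*

*(ii) Every $M$-intense vortex arc of length at most $\rho$ has total curvature $\int\kappa\,ds\le\pi/2-\delta$.*

*Then $u$ extends smoothly past $T$. In particular, (1) suffices for every $\eta$ with $\eta(0+)=0$. Bounded curvature of the vortex lines in $\{|\omega|>M\}$ also suffices.*

Two steps of the proof have independent interest. The first needs no geometric hypothesis.

**Theorem 3.** *For every suitable weak solution there is a constant $C$ such that, for all $t\in(-\frac14,0]$ and $\lambda>0$,*
$$\int_{B_{1/2}\cap\{|\omega(\cdot,t)|\le\lambda\}}|\nabla\omega(x,t)|\,dx\le C(\lambda+\lambda^{6/7}).$$
*The integral is taken over regular points.*

By the coarea formula, this bounds the area of the level surfaces of $|\omega|$, averaged over levels, uniformly in time. Constantin's area bound [Co] also averages in time.

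**Theorem 4.** *Suppose that for a.e. $t$ all $M$-intense vortex arcs are $\Lambda$-uncoiled. Then $\int_{B_r(x)}|\omega(t)|\le Cr$ for $x\in B_{1/8}$, $r\le\frac1{16}$ and a.e. $t\in(-\frac14,0)$. Moreover, the scaled energies $E,F,D$ of Section 2, centred at the origin, stay bounded as $r\to0$.*

### Origin of the method

The starting point is the idea of Hou and Shi [HS], who worked on the Euler and SQG equations following Deng, Hou and Yu [DHY]. They impose geometric conditions, such as $\int\kappa\,ds\le C_0$, only along a vortex line segment, and they integrate the vorticity along that segment.

With viscosity, vortex lines are not transported, so we use this idea at a fixed time and for all segments at once. The integral of $|\omega|$ then becomes length times flux. The geometry controls the length. The flux is measured at the ends of the segments, where Theorem 3 controls it.

The passage from a flux bound to scaled energy bounds and a blow-up limit follows the strategy of [LRT]. Our treatment of the limit is different. We show that its final vorticity vanishes on a surface, and that viscosity forces hairpin-shaped vortex lines near that surface at slightly earlier times.

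## 2. Standard facts

For cylinders with a given centre, set
$$F(r)=\frac1{r^2}\int_{Q_r}|u|^3,\qquad D(r)=\frac1{r^2}\int_{Q_r}|p|^{3/2},\qquad E(r)=\frac1r\operatorname*{ess\,sup}_t\int_{B_r}|u|^2+\frac1r\int_{Q_r}|\nabla u|^2 .$$
We use the following known results [CKN, Li, LS, Se]. Their constants depend only on bounds for $f$ and its derivatives.

**(F1)** There are $\varepsilon_0,r_0>0$ such that, if $r\le r_0$ and $F(r)+D(r)<\varepsilon_0$, then every $\nabla^ju$ is continuous on $\overline{Q_{r/2}}$ and satisfies $|\nabla^ju|\le C_jr^{-1-j}$ there.

**(F2)** For $r,\theta\in(0,1]$,
$$E(r/2)\le C(1+F(r)+D(r)),\qquad D(\theta r)\le C\theta D(r)+C\theta^{-2}F(r).$$

**(F3)** The singular set is relatively closed and has zero one-dimensional parabolic Hausdorff measure. All $\nabla^ju$ are continuous off it. Consequently:

- almost every time slice contains no singular point;
- for almost every $R$ there is no singular point with $|x|=R$;
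- the regular part of each time slice is open, dense and connected.

**(F4)** Let $(u_k,p_k)$ be suitable weak solutions, bounded in $L^3\times L^{3/2}$ on a cylinder, with forces tending to $0$ smoothly. On smaller cylinders with the same top time, a subsequence converges to an unforced suitable weak solution $(v,q)$. The convergence is strong in $L^3$ for $u_k$ and weak in $L^{3/2}$ for $p_k$.

We also use Kahane's interior analyticity theorem [Ka].

**(F5)** A bounded weak solution of the unforced equations with $\nabla u\in L^2$ in an open cylinder is analytic in $x$, uniformly on compact subsets.

The next lemma is the usual stability argument (compare [RS]).

**Lemma 2.1.** *In (F4), let $X$ be a regular point of $v$. Then for some $r>0$ and all large $k$, $u_k$ is bounded in $Q_r(X)$. Moreover $\operatorname{curl}u_k\to\operatorname{curl}v$ uniformly on $\overline{Q_r(X)}$, together with all spatial derivatives.*

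*Proof.* Centre all cylinders at $X$. For small $r$ we have $\lim_kF_k(r)\le Cr^3$. Put $d(r)=\limsup_kD_k(r)$. For a small fixed $\theta$, (F2) gives $d(\theta r)\le\frac12d(r)+Cr^3$. Hence $d(\theta^jr)\to0$, and (F1) applies at one fixed radius for all large $k$. The vorticity equation then bounds $\partial_t\nabla^j\operatorname{curl}u_k$, and the Arzelà–Ascoli theorem applies. ∎

**Lemma 2.2.** *If $v$ is an unforced suitable weak solution, then $v(\cdot,0)$ is analytic at regular points.*

*Proof.* Near a regular point $x_0$, write $v(\cdot,0)=\operatorname{curl}A$ with $A$ smooth. Let $\chi$ be a cutoff equal to $1$ near $x_0$. Solve the equations on $\mathbb R^3$ for a short time with datum $\operatorname{curl}(\chi A)$. Near $x_0$ this solution joins $v$ continuously at $t=0$. Together they form a bounded weak solution with bounded gradient in a full neighbourhood of $(x_0,0)$. Apply (F5). ∎

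## 3. Proof of Theorem 3

We combine the familiar $r^{-5/3}$ count of bad cylinders, which goes back to Scheffer, with polynomial approximation as in Yomdin's quantitative Sard theorem.

**Lemma 3.1.** *If $|g^{(7)}|\le A$ on an interval $I$ of length $s$, then*
$$\int_{I\cap\{|g|\le\lambda\}}|g'|\le C\big(\lambda+sA^{1/7}\lambda^{6/7}\big).$$

*Proof.* Divide $I$ into at most $1+s(A/\lambda)^{1/7}$ intervals $J$ with $A|J|^7\le\lambda$. On each, the Taylor polynomial $P$ of degree $6$ satisfies $|g-P|\le\lambda$ and $\int_J|g'-P'|\le\lambda$. Since $P$ has at most six intervals of monotonicity,
$$\int_{J\cap\{|g|\le\lambda\}}|g'|\le\lambda+\int_{J\cap\{|P|\le2\lambda\}}|P'|\le25\lambda .\qquad∎$$

By interpolation, $u\in L^{10/3}(Q_1)$. Using Riesz transforms, write $p=p_1+h$ with $p_1=R_iR_j(1_{B_1}u_iu_j)\in L^{5/3}$. The function $h$ is harmonic in $x$, so $h\in L^{3/2}_tL^\infty_x(B_{3/4})$. Put $G=|u|^{10/3}+|p_1|^{5/3}\in L^1(Q_1)$. For cylinders contained in $B_{3/4}\times(-1,0)$, Hölder's inequality gives
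$$F(r)+D(r)\le C\Big(r^{-5/3}\int_{Q_r}G\Big)^{9/10}+Cr. \tag{2}$$

Fix $t$. Consider the dyadic cubes $I$ that meet $B_{1/2}$ and have side $s\le s_0$, where $s_0$ is a small dyadic number independent of $t$. Call $I$ *good* if $F+D<\varepsilon_0$ on $Q_{2s}(x_I,t)$, where $x_I$ is the centre of $I$. Otherwise call it *bad*.

By (2), a bad cube has $\int_{Q_{2s}(x_I,t)}G\ge cs^{5/3}$. For fixed $s$ these cylinders have bounded overlap. So there are at most $Cs^{-5/3}$ bad cubes of side $s$.

Their total volume tends to zero with $s$. Hence the maximal good cubes cover almost all of $B_{1/2}$. There are at most $Cs^{-5/3}$ maximal good cubes of side $s$, because for $s<s_0$ each has a bad parent.

On a good cube, (F1) gives $|\nabla^7\omega|\le Cs^{-9}$. Apply Lemma 3.1 to each component of $\omega$ on each segment parallel to an axis, and integrate over the other two variables:
$$\int_{I\cap\{|\omega|\le\lambda\}}|\nabla\omega|\le C\big(\lambda s^2+\lambda^{6/7}s^{12/7}\big).$$
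The sum over maximal good cubes is therefore at most
$$C\sum_{s\le s_0\text{ dyadic}}\big(\lambda s^{1/3}+\lambda^{6/7}s^{1/21}\big)\le C(\lambda+\lambda^{6/7}).\qquad∎$$

## 4. Integration along vortex lines

The next lemma is an elementary case of the decomposition of a solenoidal field into curves, which in general is due to Smirnov.

**Lemma 4.1.** *Let $b$ be smooth and divergence free near a closed ball $\overline B$, and let $\lambda>0$. Suppose that all integral arcs of $b/|b|$ in $B\cap\{|b|>\lambda\}$ are $\Lambda$-uncoiled. Then there are $\mu\in(\lambda,2\lambda)$ and a measure $\pi$ on the set of maximal integral arcs in $U=B\cap\{|b|>\mu\}$ with total mass*
$$\|\pi\|\le\int_{\partial B}|b|+2\int_{B\cap\{\lambda<|b|<2\lambda\}}|\nabla b|, \tag{3}$$
*such that for every ball $B_r(x)$,*
$$\int_{U\cap B_r(x)}|b|\le\Lambda r\,\pi\{\gamma:\gamma\text{ meets }B_r(x)\}. \tag{4}$$

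*Proof.* By the coarea formula and Sard's theorem, $|b|$ has a regular value $\mu\in(\lambda,2\lambda)$ for which $\mu\,\mathcal H^2(B\cap\{|b|=\mu\})$ is at most the last term of (3). Let $\Sigma=\partial B\cup(B\cap\{|b|=\mu\})$, with unit normal $n$.

Every maximal arc in $U$ has finite length, since its subarcs are uncoiled. So it is not periodic, and it has an initial point $y\in\Sigma$, where $b(y)\ne0$. Call this arc $\gamma_y$. The initial points form a Borel set $\Sigma_0\subset\Sigma$. Define $d\pi=|b\cdot n|\,d\mathcal H^2$ on $\Sigma_0$. Then (3) holds.

Let $\Psi_\tau$ be the flow of $b$, and let $\tau(y)$ be the exit time from $U$. The map $(y,\tau)\mapsto\Psi_\tau(y)$ is a bijection from $\{y\in\Sigma_0,\ 0<\tau<\tau(y)\}$ onto $U$. Since $\Psi_\tau$ preserves volume, its Jacobian is $|b\cdot n|(y)$. Arclength is $ds=|b|\,d\tau$. For Borel $g\ge0$, the area formula therefore gives
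$$\int_Ug\,|b|\,dx=\int_{\Sigma_0}\int_{\gamma_y}g\,ds\,d\pi(y).$$
Taking $g=1_{B_r(x)}$ proves (4). ∎

**Lemma 4.2** (compare [LRT, Section 2]). *Suppose that, for all small $r$ and a.e. $t$ in a fixed interval $(-t_1,0)$,*
$$\|u(t)\|_{L^{12/7}(B_r(x))}\le Kr^{3/4}. \tag{5}$$
*Then $E,F,D$, centred at $(x,0)$, stay bounded as $r\to0$.*

*Proof.* The inequality $\|u\|_3^3\le\|u\|_{12/7}^{6/5}\|u\|_6^{9/5}$ and Sobolev's inequality give $F(r)\le CK^{6/5}E(r)^{9/10}$. Put $Y=1+F+D$. By (F2), $F(r/2)\le CY(r)^{9/10}$. Using (F2) again, for a small fixed $\theta$,
$$Y(\theta r)\le C\theta Y(r)+C\theta^{-2}Y(r)^{9/10}\le\tfrac12Y(r)+C'.$$
Iteration bounds $Y$, and (F2) then bounds $E$. ∎

**Proof of Theorem 4.** By (F3), choose $R\in(\frac14,\frac12)$ such that $\partial B_R\times[-\frac14,0]$ consists of regular points. Then $\omega$ is bounded on this set.

Let $\mathcal T\subset(-\frac14,0)$ be the set of times at which the hypothesis holds and there is no singular point. It has full measure. For $t\in\mathcal T$, apply Lemma 4.1 to $\omega(t)$ in $B_R$ with $\lambda=M$. By Theorem 3, the resulting measures satisfy
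$$\|\pi_t\|\le\Phi\qquad(t\in\mathcal T), \tag{6}$$
with $\Phi$ independent of $t$.

Let $\nu=1_{B_R}|\omega(t)|\,dx$. By (4), and since $|\omega|\le2M$ on $B_R\setminus U$, we have $\nu(B_r(x))\le Cr$ for all $x$ and $r$. This is the first assertion.

The field $u-\operatorname{curl}(-\Delta)^{-1}(1_{B_R}\omega)$ is harmonic in $B_R$ and bounded in $L^1(B_R)$, uniformly in $t$. Hence on $B_{3/16}$,
$$|u|\le C+CI\nu,\qquad\text{where } I\nu(y)=\int|y-y'|^{-2}\,d\nu(y').$$

Fix $x\in B_{1/8}$ and $r\le\frac1{16}$. Let $\nu_1$ be the restriction of $\nu$ to $B_{2r}(x)$. Summing over dyadic shells gives $I(\nu-\nu_1)\le C/r$ on $B_r(x)$.

For $\nu_1$ we use Hedberg's argument. With $\mathcal M$ the maximal function, $I\nu_1\le C\ell\,\mathcal M\nu_1+C/\ell$ for every $\ell>0$. Thus $I\nu_1\le C(\mathcal M\nu_1)^{1/2}$, and the weak $(1,1)$ inequality gives $\|I\nu_1\|_{L^{2,\infty}}\le Cr^{1/2}$.

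Since $12/7<2$, these bounds give (5), uniformly in $x\in B_{1/8}$. Lemma 4.2 completes the proof. ∎

## 5. Tangent flows

We now begin the proof of Theorem 1. By translation and scaling, it suffices to show that the origin is regular. **Assume that it is singular.**

Under (a) or (b), all $M$-intense arcs are $\delta$-monotone for a.e. $t$. In case (b) this is because $\xi\cdot e(t)$ cannot change sign along an arc. So Section 4 applies with $\Lambda=2/\delta$. We keep its notation $R,\mathcal T,\pi_t,\Phi$, and we may assume that (a) or (b) holds at every time in $\mathcal T$.

Let $\mathcal A$ be the class of unforced solutions $(v,q)$ on $\mathbb R^3\times(-\infty,0)$, suitable in every $Q_r$, with the following properties.

- **(A1)** The origin $(0,0)$ is singular.
- **(A2)** At the origin, $\sup_{r>0}(F(r)+D(r))<\infty$.
- **(A3)** The bound (5) holds for all $x$ and $r$ and a.e. $t$.
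- **(A4)** Every vortex arc of $v$ is $\delta$-monotone.

A *tangent flow* of $u$ at $(x_0,0)$ is a limit, in the sense of (F4) on every $Q_r$, of rescalings $u_k=r_ku(x_0+r_kx,r_k^2t)$ with $r_k\to0$.

**Lemma 5.1.** *The solution $u$ has a tangent flow $v\in\mathcal A$ at the origin. In case (a), all vortex arcs of $v$ are $\delta$-acute. Every member of $\mathcal A$ has a tangent flow in $\mathcal A$ at each of its singular points $(x_1,0)$.*

*Proof.* Lemma 4.2 and (F4) give a tangent flow $v$. Properties (A2) and (A3) follow from scaling and lower semicontinuity. Property (A1) follows from Lemma 2.1.

Let $\gamma$ be a vortex arc of $v$ at time $t$. Choose times $t_k<t$, $t_k\to t$, at which $u_k$ satisfies the rescaled hypothesis. By Lemma 2.1 and the compactness of $\gamma$, we have $\operatorname{curl}u_k(t_k)\to\operatorname{curl}v(t)$ in $C^1$ near $\gamma$.

So $\gamma$ is a $C^1$ limit of vortex arcs of $u_k(t_k)$, along which $|\operatorname{curl}u_k|\ge c>Mr_k^2$. These are rescaled $M$-intense arcs. Both monotonicity and acuteness pass to $C^1$ limits.

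The same argument applies to a member of $\mathcal A$ at $(x_1,0)$. ∎

**Lemma 5.2.** *If $v\in\mathcal A$, then $\operatorname{curl}v(\cdot,0)$ does not vanish identically on any nonempty open set of regular points.*

*Proof.* Suppose it does, and write $\Omega=\operatorname{curl}v$. By Lemma 2.2 and connectedness, $\Omega(\cdot,0)=0$ at all regular points.

Choose $\rho$ such that $\partial B_\rho\times[-1,0]$ is regular. Then $\beta(t)=\int_{\partial B_\rho}|\Omega(t)|$ tends to $0$ as $t\uparrow0$. For a.e. $t$, apply Lemma 4.1 in $B_\rho$ and let $\lambda\to0$. The last term of (3) tends to zero by dominated convergence, so
$$\int_{B_r}|\Omega(t)|\le\Lambda r\beta(t)\qquad(r\le\rho).$$

Hence a tangent flow $\tilde v\in\mathcal A$ of $v$ at the origin has zero curl. It is then harmonic in $x$, and (A3) forces $\tilde v=0$. This contradicts (A1). ∎

## 6. The vorticity of a tangent flow at the final time

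Fix a tangent flow $v\in\mathcal A$ of $u$ at the origin, with scales $r_k$. Put $b=\operatorname{curl}v(\cdot,0)$. The idea of this section is that the total flux is finite, so the same vortex arcs must be seen at many different scales.

Call a closed ball of radius $r$ in $B_R$ *$c$-charged* if its points are regular for $u$ at time $0$ and $|\omega(\cdot,0)|>\max(2M,c\Lambda r^{-2})$ on it. This inequality persists for $t$ near $0$. By (4),
$$\pi_t\{\gamma:\gamma\text{ meets the ball}\}\ge c\qquad\text{for all }t\in\mathcal T\text{ close enough to }0. \tag{7}$$
We always apply (7) to finitely many balls, and choose $t$ last.

Let $d,d'$ be chords of a $\delta$-acute arc, that is, differences of two of its points. Integrating the definition gives
$$|d\cdot\gamma'(s)|\ge\delta|d|,\qquad|d\cdot d'|\ge\delta|d||d'|. \tag{8}$$
In case (b), every chord of an $M$-intense arc at time $t$ satisfies $|d\cdot e(t)|\ge\delta|d|$.

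**Lemma 6.1.** *Case (b) is impossible. In case (a), at every regular point of $v$ at time $0$,*
$$|x\cdot b(x)|\ge\delta|x||b(x)|. \tag{9}$$

*Proof.* In case (b), first fix times $t_n\in\mathcal T$ with $t_n\to0$ and $e(t_n)\to e$. The time $t$ below is then taken from this sequence.

Let $x$ be regular with $b(x)\neq0$. By (A1), $x\ne0$. Take $\eta>0$ so small that $\overline B_\eta(x)$ is regular and $|b|>|b(x)|/2$ on it. By Lemma 2.1, for large $k$ the balls $B^k=\overline B_{\eta r_k}(r_kx)$ are $c$-charged, with $c=\eta^2|b(x)|/(2\Lambda)$.

Choose $N>\Phi/c$ large indices $k$ such that the ratios of successive scales are at most $\eta$. By (6) and (7), for $t$ near $0$ a single arc meets two of these balls. Call the meeting points $P\in B^k$ and $P'\in B^{k'}$, where $r_{k'}\le\eta r_k$. If the indices are large enough and $t$ is close enough to $0$, then
$$\frac{P-P'}{r_k}=x+O(\eta),\qquad\xi(P,t)=\frac{b(x)}{|b(x)|}+O(\eta).$$
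The implied constants do not depend on $\eta$.

In case (a), apply (8) and let $\eta\to0$. This gives (9).

In case (b), we obtain $|x\cdot e|\ge\delta|x|$ in the same way. So $b$ vanishes at all regular points of the open set $\{|x\cdot e|<\delta|x|\}$. This contradicts Lemma 5.2. ∎

This proves Theorem 1(b). From now on we assume (a).

**Lemma 6.2.** *The origin is the only singular point of $v$ at time $0$.*

*Proof.* Suppose that $(x_1,0)$ is singular and $x_1\ne0$. Let $\tilde v\in\mathcal A$ be a tangent flow of $v$ there, with scales $s_j$. Put $\tilde b=\operatorname{curl}\tilde v(\cdot,0)$. Let $x$ be regular for $\tilde v$ at time $0$, with $\tilde b(x)\ne0$. We claim that
$$|x\cdot x_1|\ge\delta|x||x_1|. \tag{10}$$
The claim confines $\tilde b$ to a double cone, which contradicts Lemma 5.2.

Take $\eta$ small, put $c=\eta^2|\tilde b(x)|/(2\Lambda)$, and fix an integer $N>2\Phi/c$. Choose $N$ large indices $j$, with $s_j\le\eta$ and successive ratios at most $\eta$. Then choose $N$ sufficiently large indices $k$, with successive ratios of the $r_k$ at most $\eta$. By Lemma 2.1, applied twice, all $N^2$ balls
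$$B^{kj}=\overline B_{\eta r_ks_j}\big(r_k(x_1+s_jx)\big)$$
are $c$-charged. Fix $t\in\mathcal T$ for which (7) holds for all of them.

For each $k$, let $\mathcal G_k$ be the set of arcs that meet at least two of the $N$ balls $B^{kj}$. Summing (7) over $j$ gives $Nc\le\Phi+N\pi_t(\mathcal G_k)$. So $\pi_t(\mathcal G_k)>c/2$.

Since $Nc/2>\Phi$, two of the sets $\mathcal G_k$ intersect. A single arc therefore contains points $P\in B^{kj}$, $P'\in B^{kj'}$ and $P''\in B^{k'j''}$, with $s_{j'}\le\eta s_j$ and $r_{k'}\le\eta r_k$. Its chords satisfy
$$\frac{P-P'}{r_ks_j}=x+O(\eta),\qquad\frac{P-P''}{r_k}=x_1+O(\eta).$$
Apply the second inequality in (8) and let $\eta\to0$. This proves (10). ∎

## 7. Null surfaces and hairpins

The next result is local and does not use the geometric hypotheses. Near a smooth surface $\Sigma$ we use normal coordinates $(y,z)$, where $y\in\Sigma$ is the nearest point and $z$ is the signed distance.

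**Proposition 7.1.** *Let $(y_0,0)$ be a regular point of an unforced solution $v$ with vorticity $\Omega$. Let $\Sigma$ be a smooth surface through $y_0$. Suppose that near $y_0$,*
$$\Omega(\cdot,0)=z^ma(y)+O(|z|^{m+1}),\qquad m\ge1,\quad a(y_0)\ne0.$$
*Then $a$ is tangent to $\Sigma$. If $\operatorname{div}_\Sigma a(y_0)\neq0$, then at every time $t<0$ close to $0$ there is a vortex arc whose end tangents have negative inner product.*

*Proof.* Let $n=\nabla z$ and $w=\Omega\cdot n$. Expand $\operatorname{div}\Omega(\cdot,0)=0$ in powers of $z$. The term of order $m-1$ gives $a\cdot n=0$. The term of order $m$ gives
$$w(\cdot,0)=c(y)z^{m+1}+O(|z|^{m+2}),\qquad c=-\frac{\operatorname{div}_\Sigma a}{m+1}.$$

*Step 1: orders of vanishing.* Work in a small backward neighbourhood of $(y_0,0)$ on which $d=|z|+|t|^{1/2}\le1$. Let $\mathcal O_j$ be the class of scalar or vector functions $g$ whose spatial derivatives are all continuous up to $t=0$ and satisfy
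$$|\partial_y^\alpha\partial_z^lg|\le C_{\alpha,l}\,d^{(j-l)_+}\qquad\text{for all }\alpha,l.$$
By (F1), $v,\Omega\in\mathcal O_0$. We use the following fact.

$(*)$ *Let $g\in\mathcal O_0$ solve $\partial_tg=\mathcal Lg+h$, where $\mathcal L$ is a spatial differential operator of order at most two with coefficients in $\mathcal O_0$. If $h\in\mathcal O_{j-2}$ and $g(\cdot,0)=O(|z|^j)$, then $g\in\mathcal O_j$.*

To prove it, suppose that $\partial_y^\alpha\partial_z^lg=O(d^{\min(i,(j-l)_+)})$ for all $\alpha,l$. This holds for $i=0$. The equation gives
$$\partial_t\partial_y^\alpha\partial_z^lg=O\big(d^{\min(i,(j-l-2)_+)}\big).$$
At $t=0$ we have $\partial_y^\alpha\partial_z^lg=O(|z|^{(j-l)_+})$. Integrating from $0$ to $t$ and using $|t|\le d^2$, we obtain the assumed bound with $i+2$ in place of $i$. Induction proves $(*)$.

*Step 2: the leading profile.* Let $P_j(z,t)=\sum_i\frac{t^i}{i!}\partial_z^{2i}z^j$ be the heat polynomial. It lies in $\mathcal O_j$ and solves $\partial_tP_j=\partial_z^2P_j$. We claim that
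$$\Omega-aP_m\in\mathcal O_{m+1},\qquad w-cP_{m+1}\in\mathcal O_{m+2}. \tag{11}$$

We have $\partial_t\Omega=\mathcal L\Omega$, where $\mathcal Lg=\Delta g-v\cdot\nabla g+g\cdot\nabla v$. In normal coordinates, each term of $\mathcal L-\partial_z^2$ contains at most one $z$-derivative. Hence $(\partial_t-\mathcal L)(aP_m)\in\mathcal O_{m-1}$. Applying $(*)$ to $\Omega-aP_m$ gives the first claim. In particular, $\Omega\in\mathcal O_m$.

The normal component satisfies $\partial_tw=\Delta w-v\cdot\nabla w+h$, where
$$h=\Omega\cdot(v\cdot\nabla n)+n\cdot(\Omega\cdot\nabla v)-\Omega\cdot\Delta n-2\sum_i\nabla n_i\cdot\nabla\Omega_i.$$
Since $n\cdot\nabla n_i=0$, the last term contains only $y$-derivatives of $\Omega$. So $h\in\mathcal O_m$. Also $(\partial_t-\Delta+v\cdot\nabla)(cP_{m+1})\in\mathcal O_m$. Applying $(*)$ to $w-cP_{m+1}$ gives the second claim.

*Step 3: the hairpin.* Put $t=-\varepsilon^2$, $z=\varepsilon\zeta$ and $H_j(\zeta)=P_j(\zeta,-1)$. By (11), for bounded $\zeta$ the integral curves of $\varepsilon^{-m}\Omega(\cdot,t)$ satisfy
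$$\dot y=a(y)H_m(\zeta)+O(\varepsilon),\qquad\dot\zeta=c(y)H_{m+1}(\zeta)+O(\varepsilon). \tag{12}$$

The $H_j$ are rescaled Hermite polynomials. So $H_m$ has a simple real zero $\zeta_0$, and $H_{m+1}(\zeta_0)\ne0$.

Consider the solution of (12) with $\varepsilon=0$ that starts at $(y_0,\zeta_0)$. Since $c(y_0)\ne0$, it has $\dot\zeta\ne0$ on a small interval $[-\tau,\tau]$. After decreasing $\tau$, we have
$$H_m(\zeta(-\tau))\,H_m(\zeta(\tau))<0,\qquad a(y(-\tau))\cdot a(y(\tau))>0.$$

By Gronwall's inequality, the solutions of (12) with the same initial point converge to this solution uniformly on $[-\tau,\tau]$ as $\varepsilon\to0$. For small $\varepsilon$ they have $\dot\zeta\ne0$, so $\Omega\neq0$ along them and they trace vortex arcs. Finally, $\varepsilon^{-m}\Omega=aH_m+O(\varepsilon)$. So the values of $\Omega$ at the two ends have negative inner product. ∎

## 8. Proof of Theorem 1(a)

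By Lemmas 2.2, 5.2, 6.1 and 6.2, the field $b$ is analytic on $\mathbb R^3\setminus\{0\}$, is not identically zero, and satisfies (9). By Lemma 5.1, all vortex arcs of $v$ are $\delta$-acute. We derive a contradiction.

**Step 1: $b$ vanishes on a surface.** Let $Z=\{x\ne0:b(x)=0\}$. By (9), $Z$ is also the zero set of $g=x\cdot b$, so $g\not\equiv0$. As the zero set of a nontrivial analytic function, $Z$ has locally finite $\mathcal H^2$ measure in $\mathbb R^3\setminus\{0\}$ [Fe, §3.4].

Since $b$ is a curl, $g$ has mean zero on every sphere centred at the origin. So $g$ takes both signs. Choose a segment that avoids the origin and has opposite signs of $g$ at its ends. Every small translate of this segment meets $Z$. Projecting along the segment gives $\mathcal H^2(Z)>0$.

Let $Z_m$ be the set where $b$ vanishes to order exactly $m$, so that $Z=\bigcup_{m\ge1}Z_m$. Near a point of $Z_m$, some derivative $G=\partial^\alpha b_i$ with $|\alpha|=m-1$ has $\nabla G\neq0$. There $Z_m$ is contained in a connected analytic surface patch $\Sigma=\{G=0\}$. These patches satisfy
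$$\mathcal H^2(Z_m\cap\Sigma)>0\quad\Longrightarrow\quad\Sigma\subset Z_m. \tag{13}$$
Indeed, the derivatives of $b$ of order less than $m$ are analytic on $\Sigma$ and vanish on a set of positive measure. So they vanish on all of $\Sigma$, while $\nabla G\ne0$ there.

Fix $m$ with $\mathcal H^2(Z_m)>0$. Let $S$ be the set of points of $Z_m$ near which $Z_m$ is an analytic surface. Countably many patches cover $Z_m$, so $S\neq\emptyset$ by (13).

Also, $S$ is relatively closed in $Z_m$. Indeed, if $x\in Z_m$ is a limit of points of $S$, then the patch at $x$ contains an open piece of $S$, and (13) applies.

**Step 2: a conserved flux on $S$.** On $S$, define $a=\pm\partial_n^mb/m!$, and put $\sigma=|\nabla^mb|$. Since all lower derivatives vanish on $S$, we have $\sigma=m!\,|a|>0$ there.

Divide (9) by $|z|^m$ and let $z\to0$. This gives $|x\cdot a|\ge\delta|x||a|$. We fix the sign of $a$ by requiring $x\cdot a>0$, which makes $a$ a smooth field on all of $S$.

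All vortex arcs of $v$ are acute. By Proposition 7.1, $a$ is therefore tangent to $S$, and
$$\operatorname{div}_Sa=0.$$

We claim that
$$\int_Sa\cdot\nabla\phi\,d\mathcal H^2=0\qquad\text{for all }\phi\in C_c^\infty(\mathbb R^3\setminus\{0\}). \tag{14}$$
Let $\chi$ be smooth, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Since $S$ is closed in $Z_m$, the field $\phi\,\chi(\sigma/\varepsilon)\,a$ has compact support in $S$. So its surface divergence integrates to zero.

The function $\sigma$ is locally Lipschitz, and $|a|\le\sigma$. Hence the term in which the derivative falls on $\chi$ is at most
$$C\,\mathcal H^2\big(S\cap\operatorname{supp}\phi\cap\{\varepsilon\le\sigma\le2\varepsilon\}\big).$$
This tends to zero with $\varepsilon$, because $\mathcal H^2(S\cap\operatorname{supp}\phi)<\infty$. This proves (14).

Apply (14) to radial functions $\phi$. It shows that
$$J=\int_S\psi(|x|)\,\frac{x\cdot a}{|x|}\,d\mathcal H^2$$
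has the same value for all $\psi\in C_c^\infty(0,\infty)$ with $\int\psi=1$. Since $S\ne\emptyset$ and $x\cdot a>0$, we have $J>0$.

**Step 3: the flux vanishes at infinity.** By (A2) and (F4), there are $R_j\to\infty$ such that $R_jv(R_jx,R_j^2t)$ converges to a suitable weak solution. By (F3), this limit is regular at time $0$ on some shell $\rho_1\le|x|\le\rho_2$ with $0<\rho_1<\rho_2$. For large $j$, Lemma 2.1 gives
$$|\nabla^ib|\le CR_j^{-2-i}\quad\text{on }\{\rho_1R_j\le|x|\le\rho_2R_j\},\qquad i\le m+1. \tag{15}$$

For smooth $G$ and smooth compactly supported $\phi\ge0$, we have the Kato-type inequality
$$2\int_{\{G=0\}}\phi\,|\nabla G|\,d\mathcal H^2\le\int|\operatorname{div}(\phi\nabla G)|\,dx. \tag{16}$$
To see this, integrate $\operatorname{div}(\phi\nabla G)$ against $\max(-1,\min(1,G/\varepsilon))$. This bounds $\varepsilon^{-1}\int_{\{|G|<\varepsilon\}}\phi|\nabla G|^2$ by the right side of (16). Then let $\varepsilon\to0$, using the coarea formula on the set where $\nabla G\ne0$.

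Take $\psi_0\in C_c^\infty(\rho_1,\rho_2)$ with $\psi_0\ge0$ and $\int\psi_0=1$. Put $\phi(x)=R_j^{-1}\psi_0(|x|/R_j)$. Apply (16) to all the functions $G=\partial^\alpha b_i$ with $|\alpha|=m-1$, each of which vanishes on $S$. By (15),
$$J\le\int_S\phi\,|a|\,d\mathcal H^2\le C\int\big(|\nabla\phi||\nabla^mb|+\phi\,|\nabla^{m+1}b|\big)\,dx\le CR_j^{-m-1}\longrightarrow0.$$

This contradicts $J>0$. So the origin is regular, and Theorem 1 is proved. ∎

## 9. Proof of Corollary 2

Under (i), along an $M$-intense arc of length at most $\rho$ we have $|\gamma'(s)\cdot\gamma'(s')|\ge\delta$. By continuity this inner product is positive. Under (ii), it is at least $\sin\delta$. In both cases such arcs are $\delta'$-acute, with $\delta'=\sin\delta$.

An acute arc of length $\rho$ has a chord of length at least $\delta'\rho$. So every $M$-intense arc inside a ball of radius $r<\delta'\rho/2$ has length less than $\rho$, and is $\delta'$-acute.

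The energy inequality gives $u\in L^3$ and $p\in L^{3/2}$ on $\mathbb R^3\times(0,T)$, so $u$ is suitable up to time $T$. Theorem 1(a), rescaled to $Q_r(x_0,T)$ for small $r$, shows that every point $(x_0,T)$ is regular.

By the same global integrability, (F1) bounds $u$ for large $|x|$ and $t$ near $T$. By compactness, $u$ is bounded on $\mathbb R^3\times(T-\tau,T)$ for some $\tau>0$. Hence it extends smoothly past $T$. ∎

We do not know whether the angle $\pi/2$ in Theorem 1(a) can be increased.

## References

[BB] H. Beirão da Veiga, L. C. Berselli, On the regularizing effect of the vorticity direction in incompressible viscous flows, *Differential Integral Equations* 15 (2002).

[BdV] H. Beirão da Veiga, Open problems concerning the Hölder continuity of the direction of vorticity for the Navier–Stokes equations, arXiv:1604.08083.

[Be] L. C. Berselli, Some geometric constraints and the problem of global regularity for the Navier–Stokes equations, *Nonlinearity* 22 (2009).

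[CF] P. Constantin, C. Fefferman, Direction of vorticity and the problem of global regularity for the Navier–Stokes equations, *Indiana Univ. Math. J.* 42 (1993).

[CKN] L. Caffarelli, R. Kohn, L. Nirenberg, Partial regularity of suitable weak solutions of the Navier–Stokes equations, *Comm. Pure Appl. Math.* 35 (1982).

[Co] P. Constantin, Navier–Stokes equations and area of interfaces, *Comm. Math. Phys.* 129 (1990).

[DHY] J. Deng, T. Y. Hou, X. Yu, Geometric properties and nonblowup of 3D incompressible Euler flow, *Comm. Partial Differential Equations* 30 (2005).

[Fe] H. Federer, *Geometric Measure Theory*, Springer, 1969.

[GM] Y. Giga, H. Miura, On vorticity directions near singularities for the Navier–Stokes flows with infinite energy, *Comm. Math. Phys.* 303 (2011).

[Gr] Z. Grujić, Logarithmic depletion of vortex stretching and singularity evasion in the 3D Navier–Stokes equations, arXiv:2607.08866; see also arXiv:2609.05720.

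[HS] T. Y. Hou, Z. Shi, Dynamic growth estimates of maximum vorticity for 3D incompressible Euler equations and the SQG model, arXiv:1011.5514.

[Ka] C. Kahane, On the spatial analyticity of solutions of the Navier–Stokes equations, *Arch. Rational Mech. Anal.* 35 (1969).

[Li] F.-H. Lin, A new proof of the Caffarelli–Kohn–Nirenberg theorem, *Comm. Pure Appl. Math.* 51 (1998).

[LR] Z. Lei, X. Ren, A simplified proof of finite-time blowup of Navier–Stokes with smooth forcing, arXiv:2611.41379.

[LRT] Z. Lei, X. Ren, G. Tian, A geometric characterization of potential Navier–Stokes singularities, arXiv:2501.08976.

[LS] O. A. Ladyzhenskaya, G. A. Seregin, On partial regularity of suitable weak solutions to the three-dimensional Navier–Stokes equations, *J. Math. Fluid Mech.* 1 (1999).

[RS] W. Rusin, V. Šverák, Minimal initial data for potential Navier–Stokes singularities, *J. Funct. Anal.* 260 (2011).

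[Se] J. Serrin, On the interior regularity of weak solutions of the Navier–Stokes equations, *Arch. Rational Mech. Anal.* 9 (1962).
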